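\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmlinks}{Theorem \ref{links}}
\newtheorem*{thmknots}{Theorem \ref{knots}}
\newtheorem*{thmspace}{Theorem \ref{space}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{step}{Step}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\Isom}{\mathrm{Isom}(\mathbb{H}^3)}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\wN}{\widetilde{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}

\title{Fibered knot complements that Benjamini--Schramm converge to hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct hyperbolic fibered knots in $S^3$ whose complements have arbitrarily large injectivity radius outside an arbitrarily small fraction of their volume. To each cusped hyperbolic surface bundle we associate a sequence of fibered knots of one genus, all obtained from a fixed link by plumbing a single Hopf band. After augmenting these knots by a fixed number of circles, we prove that the complements Benjamini--Schramm converge to the infinite cyclic cover of the bundle. The limit survives Dehn filling of the added circles. Varying the bundle then gives convergence to $\HH$. The same holds with $S^3$ replaced by any closed oriented $3$-manifold.
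\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete orientable hyperbolic $3$-manifold of finite volume. The \textit{injectivity radius} $\inj_M(x)$ is half the length of a shortest homotopically nontrivial loop through $x$. A sequence of such manifolds $M_n$ \textit{Benjamini--Schramm converges to $\HH$} if, for every $R>0$,
\begin{equation}\label{BS}
\frac{\vol\{x\in M_n:\inj_{M_n}(x)<R\}}{\vol(M_n)}\longrightarrow 0.
\end{equation}
Thus a ball of fixed radius about a random point of $M_n$ is, with probability tending to one, a ball of hyperbolic space. See \cite{ABB} for the general theory.

It is hard to combine large injectivity radius with simple topology. Adams--Reid \cite{AR} showed that every hyperbolic link complement in $S^3$ contains a closed geodesic of length less than $7.36$. Lackenby--Purcell \cite{LP} proved that the maximal cusp of a hyperbolic alternating knot takes up a definite fraction of the volume, so alternating knots never satisfy (\ref{BS}). In the other direction, Purcell--Souto \cite{PS} found knot complements with arbitrarily large injectivity radius at \textit{some} point, and Fuchs--Purcell--Stewart \cite{FuPS} gave a construction of such knots from augmented links. These results concern the geometry near a chosen base point. Brock--Dunfield \cite{BD} obtained (\ref{BS}) for a sequence of integer homology spheres. This leaves the following question.

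\begin{quote}
\textit{Can a sequence of hyperbolic knot complements in $S^3$ Benjamini--Schramm converge to $\HH$?}
\end{quote}

As far as we know, it has been open even for links with arbitrarily many components. One reason for interest in it is arithmetic. Sequences of distinct congruence arithmetic manifolds satisfy (\ref{BS}) (see the survey \cite{FHR}), so a negative answer for links would have implied that there are only finitely many congruence link complements.

We answer the question affirmatively, and our knots are fibered. The construction has a parallel in Gir\~ao's work \cite{Gi} on the fibration of augmented links. There a Seifert surface is separated into a core and a collection of Hopf bands. The core alone decides whether the surface is a fiber, wherever the bands are placed, and conclusions about the augmented link are then passed to its Dehn fillings. We use a similar freedom to prescribe geometry. We fix the core, add one Hopf band, and move the band by the powers of a pseudo-Anosov map of a subsurface. The ambient manifold does not change and the knot stays fibered. Meanwhile the complement acquires two long regions modeled on the mapping torus of that map. We prove that these regions hold almost all of the volume, first for an augmented link and then for the knot.

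The next section gives the precise statements.

\section{Benjamini--Schramm limits and main results}

Hyperbolic manifolds are complete, connected and orientable. We use the same letter for a compact manifold bounded by tori and for its interior.

Let $\mathcal H$ be the space of isometry classes of pointed hyperbolic $3$-manifolds, with the geometric topology. In it, $(M_j,x_j)\to(M,x)$ if every compact connected neighborhood of $x$ embeds in $M_j$ for large $j$, with $x\mapsto x_j$ and bilipschitz constants tending to $1$. Isometries and embeddings may reverse orientation.

Let $N$ be a noncompact hyperbolic $3$-manifold of finite volume, with a fibration over the circle with connected fiber. We call $N$ a \textit{cusped bundle}, and write $\wN$ for the corresponding infinite cyclic cover. For $x\in N$, the point $(\wN,\tilde x)\in\mathcal H$ does not depend on the lift $\tilde x$ of $x$.

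\begin{definition}
A sequence $M_n$ of finite volume hyperbolic $3$-manifolds \textit{Benjamini--Schramm converges to $\wN$} if, for every bounded continuous $U:\mathcal H\to\mathbb R$,
$$\frac1{\vol(M_n)}\int_{M_n}U(M_n,x)\,dx\longrightarrow\frac1{\vol(N)}\int_N U(\wN,\tilde x)\,dx .$$
\end{definition}

Fix a closed connected oriented $3$-manifold $W$ and a fibered link $J\subset W$. Every $W$ contains such a link, and the main case is the unknot in $S^3$. Given a cusped bundle $N$, we construct in section \ref{setup} fibered knots $K_n\subset W$, for $n\ge 1$. They all have the same genus, and their fibers are obtained from the fiber of $J$ by plumbing positive Hopf bands. We also construct \textit{augmented links} $L_n\subset W$, each consisting of $K_n$ and a fixed number of \textit{augmenting circles}.

\begin{thm}\label{links}
The links $L_n$ are hyperbolic, and $W-L_n$ Benjamini--Schramm converges to $\wN$.
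\end{thm}

The limit is unchanged when the augmenting circles are filled back in.

\begin{thm}\label{knots}
For large $n$ the fibered knot $K_n$ is hyperbolic. The complements $W-K_n$ Benjamini--Schramm converge to $\wN$, and $\vol(W-K_n)/n\to 2\vol(N)$.
\end{thm}

Letting $N$ run through a tower of covers, we obtain the answer to the question above.

\begin{thm}\label{space}
There is a sequence of hyperbolic fibered knots in $S^3$ whose complements Benjamini--Schramm converge to $\HH$. More generally, such a sequence exists in every $W$, with fibers obtained from the fiber of any given fibered link $J\subset W$ by plumbing positive Hopf bands.
\end{thm}

\begin{remark}
Several ingredients have precedents. The plumbing principle used in \cite{Gi} is due to Stallings and Gabai. Colin--Honda \cite{CH} used plumbing to make monodromies pseudo-Anosov, and Misev \cite{Ms} varied a plumbing arc to get infinite families of fibered knots. Fibered knots of fixed genus and unbounded volume were found by Baker--Futer--Purcell--Schleimer \cite{BFPS} in $S^3$ and by Oakley \cite{Oa} in every $W$. Our topological construction is close to theirs. The idea of letting a long piece of $\wN$ dominate the volume is that of Brock--Dunfield \cite{BD}; see also Namazi--Souto \cite{NS}. Our contribution is to carry it out inside a knot complement, for an arbitrary cusped bundle. Unlike the crossing circles of \cite{Gi}, our augmenting circles may be knotted.
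\end{remark}

Section \ref{tools} states the results we quote. Section \ref{setup} constructs $K_n$ and $L_n$. Theorems \ref{links}, \ref{knots} and \ref{space} are proved in sections \ref{prooflinks}, \ref{filling} and \ref{towers}, respectively.

\section{Hopf plumbing and Kleinian groups}\label{tools}

An \textit{open book} for $W$ is a pair $(\Sigma_0,h)$ formed by the fiber and the monodromy of a fibered link in $W$. The map $h$ is the identity near $\partial\Sigma_0$, and its mapping torus is the link exterior. We write $\tau_b$ for the right-handed Dehn twist about a curve $b$. Maps of subsurfaces are extended by the identity.

\begin{definition}
Let $\beta$ be a properly embedded arc in $\Sigma_0$. Attach a $1$-handle at $\partial\beta$ to get an oriented surface $\Sigma$, and let $b$ be the union of $\beta$ and the core of the handle. The pair $(\Sigma,h\tau_b)$ is obtained by \textit{plumbing a positive Hopf band along $\beta$}.
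\end{definition}

\begin{thm}[Stallings \cite{St}, Gabai \cite{Ga}]\label{plumb}
If $(\Sigma_0,h)$ is an open book for $W$, then so is $(\Sigma,h\tau_b)$, for every choice of $\beta$.
\end{thm}

The next result is the compactness theorem for acylindrical pared manifolds.

\begin{thm}[Thurston {\cite[\S7]{Th1}}]\label{compact}
Let $Y$ be a finite volume hyperbolic $3$-manifold with totally geodesic boundary. The discrete faithful representations $\pi_1(Y)\to\PSL$ that send parabolic elements to parabolic elements form a compact set, up to conjugation.
\end{thm}

Let $F$ be a compact connected oriented surface with $\chi(F)<0$. Let $\ML(F)$ be the space of compactly supported measured laminations in its interior, and $\PML(F)$ its projectivization. Two laminations $\mu,\mu'$ \textit{fill} $F$ if $i(\mu,\nu)+i(\mu',\nu)>0$ for all nonzero $\nu\in\ML(F)$. This is an open condition on the pair, since $i$ is continuous and $\PML(F)$ is compact. We refer to \cite{FLP,FM} for the standard facts about pseudo-Anosov maps.

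Let $AH(F)$ be the set of discrete faithful representations $\pi_1(F)\to\PSL$ that send peripheral elements to parabolics. For $\sigma\in AH(F)$, a curve $\alpha$ and a weight $s>0$, let $\ell_\sigma(s\alpha)$ be $s$ times the translation length of $\sigma(\alpha)$.

\begin{thm}\label{double}
Let $\sigma_j\in AH(F)$, and let $\mu_j^\pm$ be weighted simple closed curves converging to nonzero laminations $\mu^\pm\in\ML(F)$.
\begin{itemize}
\item[(a)] {\rm(Thurston \cite[Theorem 6.3]{Th2})} If $\mu^+,\mu^-$ fill $F$ and the lengths $\ell_{\sigma_j}(\mu_j^\pm)$ are bounded, then after conjugation a subsequence of $\sigma_j$ converges in $AH(F)$.
\item[(b)] {\rm(Brock \cite{Br}, with Thurston \cite{Th0} and Bonahon \cite{Bo})} Suppose $\sigma_j\to\sigma$ and $\ell_{\sigma_j}(\mu_j^\pm)\to0$. Suppose the supports of $\mu^\pm$ are distinct and minimal, and each meets every essential non-peripheral curve. Then $\sigma$ is doubly degenerate, and these supports are its two ending laminations.
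\item[(c)] {\rm(Minsky \cite{Mi}, Brock--Canary--Minsky \cite{BCM})} Two doubly degenerate representations with the same unordered pair of ending laminations are conjugate in $\Isom$.
\end{itemize}
\end{thm}

We need the covering theorem only in the following special case.

\begin{thm}[Thurston \cite{Th0}, Canary \cite{Ca}]\label{cover}
Let $\Delta<\PSL$ be the fiber group of a cusped bundle, and let $\Gamma$ be a torsion-free discrete subgroup of $\PSL$ containing $\Delta$. Then either $\Delta$ has finite index in $\Gamma$, or $\Delta$ is normal, with quotient $\mathbb Z$, in a finite index subgroup of $\Gamma$.
\end{thm}

The \textit{normalized length} of a slope on a cusp torus is its Euclidean length divided by the square root of the area of the torus.

\begin{thm}[Hodgson--Kerckhoff \cite{HK}, Brock--Bromberg \cite{BB}; see \cite{FPS}]\label{fill}
Given $m\geq1$ and $\epsilon>0$, there is a number $\Lambda$ with the following property. Let $M$ be obtained from a finite volume hyperbolic $3$-manifold $X$ by filling $m$ of its cusps along slopes of normalized length at least $\Lambda$. Then $M$ is hyperbolic, $\vol(M)<\vol(X)$, and $\{x\in X:\inj_X(x)\ge\epsilon\}$ has a $(1+\epsilon)$-bilipschitz embedding in $M$.
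\end{thm}

\section{Set up}\label{setup}

Let $N$ be a cusped bundle, with compact fiber $F$ of genus $r$ with $q\geq 1$ boundary components. Its monodromy $\phi$ is in a pseudo-Anosov class, so $r+q-1\ge1$. We assume that $\phi$ is the identity near $\partial F$. This can be arranged by passing to the mapping torus of a power of $\phi$, which changes neither $\wN$ nor the limit in Definition 1. In the volume formula of Theorem \ref{knots}, $N$ denotes the bundle after this replacement.

\subsection*{The core}
Plumb positive Hopf bands to the fiber of $J$ until its boundary is connected. Then take the boundary connected sum with $r+q-1$ fibers of the right-handed trefoil and with one positive Hopf band. These sums are also plumbings of positive Hopf bands. We obtain an open book $(\Sigma_0,h)$ for $W$, where $\Sigma_0$ has genus at least $r+q-1$ and two boundary components $d_1,d_2$. The map $h$ moves the nonseparating curves of a trefoil summand, so it acts nontrivially on $\PML(\Sigma_0)$.

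Choose an arc $\beta\subset\Sigma_0$ from $d_1$ to $d_2$, form $\Sigma$ and $b$ as in Definition 2, and put $\tau=\tau_b$. The boundary of $\Sigma$ is connected. We push $\Sigma_0$ into the interior of $\Sigma$. Its complement is then a pair of pants bounded by $d_1$, $d_2$ and $\partial\Sigma$, and $b$ crosses each of $d_1,d_2$ once.

\begin{lem}\label{position}
There is an orientation preserving embedding of $F$ in the interior of $\Sigma_0$ with the following properties, where $c=\partial F$ and $c_1$ is a component of $c$.
\begin{itemize}
\item[(a)] $\Sigma_0-F$ is connected and has negative Euler characteristic.
\item[(b)] The curves $c_1$ and $h(c_1)$ fill $\Sigma_0$.
\item[(c)] The curves $c_1$ and $\tau(c_1)$ fill $\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
Glue to $F$, along all of $\partial F$, a connected surface with $q+2$ boundary components and suitable genus. The result is homeomorphic to $\Sigma_0$, which gives an embedding satisfying (a). We will change it by a homeomorphism of $\Sigma_0$.

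Attracting laminations of pseudo-Anosov maps are dense in $\PML(\Sigma_0)$. Hence there is a pseudo-Anosov map $\psi$ of $\Sigma_0$ whose attracting lamination $\lambda$ is not projectively fixed by $h$. Both $\lambda$ and $h(\lambda)$ are minimal, filling and uniquely ergodic. Each therefore has zero intersection number only with its own multiples, and the pair $\lambda,h(\lambda)$ fills $\Sigma_0$.

The pair $\lambda,b$ fills $\Sigma$. Indeed, since $\Sigma-\Sigma_0$ is a pair of pants, any $\nu\in\ML(\Sigma)$ with $i(\nu,\lambda)=0$ is a nonnegative combination of $\lambda,d_1,d_2$. The curve $b$ crosses $d_1$ and $d_2$. So it is not such a combination, and it crosses $\lambda$ as well.

Now $\psi^m(c_1)\to\lambda$ projectively. Replace $F$ by $\psi^m(F)$ with $m$ large. As filling is an open condition, (b) holds and $c_1,b$ fill $\Sigma$. For every simple closed curve $\gamma$ we have \cite[Proposition 3.4]{FM}
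$$\big|\,i(\tau(c_1),\gamma)-i(c_1,b)\,i(b,\gamma)\,\big|\le i(c_1,\gamma).$$
Since $i(c_1,b)>0$, a curve missing $c_1$ and $\tau(c_1)$ has zero intersection number with $b$. It is therefore trivial or peripheral. This proves (c).
\end{proof}

Fix such an embedding, and let $G$ be the closure of $\Sigma-F$. By (a), the components of $c$ are essential, pairwise non-isotopic, and not isotopic to $d_1$, $d_2$ or $\partial\Sigma$.

\subsection*{The knots and their augmentations}
Plumb a positive Hopf band to $(\Sigma_0,h)$ along the arc $\phi^n(\beta)$. By Theorem \ref{plumb} this gives a fibered knot $K_n\subset W$ with fiber $\Sigma$. Its monodromy is $h\phi^n\tau\phi^{-n}$, which is conjugate to
\begin{equation}\label{mono}
\phi^{-n}\,h\,\phi^{n}\,\tau .
\end{equation}

We build the exterior $M_n$ of $K_n$ from two \textit{blocks} $B_\tau$ and $B_h$. For $f\in\{\tau,h\}$, let $B_f=\Sigma\times[0,1]$. Parametrize its bottom by $x\mapsto(x,0)$ and its top by $x\mapsto(f^{-1}(x),1)$. In these parametrizations, glue
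\begin{itemize}
\item[] the top of $B_\tau$ to the bottom of $B_h$ by $\phi^n$;
\item[] the top of $B_h$ to the bottom of $B_\tau$ by $\phi^{-n}$.
\end{itemize}
The result is the mapping torus of (\ref{mono}).

Both gluings fix $c$. The \textit{augmenting circles} are the $2q$ components of $c$ in the two gluing surfaces, and $L_n$ is their union with $K_n$. Let $X_n$ be the exterior of $L_n$. The gluing surfaces meet $X_n$ in two copies $F_1,F_2$ of $F$ and two copies of $G$. We identify $F_1$ and $F_2$ with $F$ by the parametrizations coming from $B_h$.

The part of $B_f$ lying in $X_n$ is again a copy of $\Sigma\times[0,1]$, and we still call it a block. It has four \textit{faces}: the components of $\Sigma\times\{0,1\}$ minus annular neighborhoods of $c\times\{0\}$ and $f^{-1}(c)\times\{1\}$. Two are $F$-faces and two are $G$-faces. All are incompressible in the block.

Let $Y$ be $X_n$ cut along $F_1\cup F_2$, that is, the two blocks glued along their $G$-faces. Since $\phi$ is the identity on $G$, \textit{the manifold $Y$ does not depend on $n$}. Its boundary consists of four $F$-faces and a union $P$ of annuli and one torus.

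\begin{lem}\label{hyp}
Each $X_n$ is hyperbolic of finite volume. The manifold $Y-P$ has a finite volume hyperbolic metric with totally geodesic boundary.
\end{lem}

\begin{proof}
Let $Z$ be either $X_n$ or the double of $Y$ along its $F$-faces. It suffices to show that $Z$ is hyperbolic, because by Mostow--Prasad rigidity the doubling surface is then totally geodesic.

The manifold $Z$ is bounded by tori. It is a union of handlebodies along incompressible faces, so it is irreducible and the faces are incompressible in it. It is not Seifert fibered. Otherwise an $F$-face, having negative Euler characteristic, would be isotopic to a horizontal surface and would meet every boundary torus. But it misses the tori coming from $\partial\Sigma$. By Thurston's hyperbolization theorem \cite{Th3}, it remains to show that every incompressible torus $T\subset Z$ is boundary parallel.

Isotope $T$ to meet the faces minimally. It does not lie in a block, so the faces cut it into incompressible annuli, none parallel into a face. Let $A\subset B_f$ be one of them. We use the description of incompressible surfaces in products \cite[\S3]{Wa}.

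\textbf{Case 1.} \textit{Both components of $\partial A$ lie in the top, or both in the bottom.} Then $A$ is parallel to an annulus $A'$ at that level. As $A'$ is not contained in a face, it contains a component of the copy of $c$ at that level. It contains only one, since no two components are isotopic. Thus both curves of $\partial A$ are parallel in their faces to this component, and $A$ is parallel to the corresponding annulus of $\partial Z\cap B_f$.

\textbf{Case 2.} \textit{$A$ runs from the bottom to the top.} Then $A$ is isotopic to $\gamma\times[0,1]$, where $\gamma$ has zero intersection number with $c$ and with $f^{-1}(c)$. If $f=\tau$, then $\gamma$ is parallel to $\partial\Sigma$, by Lemma \ref{position}(c). If $f=h$, then Lemma \ref{position}(b) shows that $\gamma$ can be isotoped off $\Sigma_0$, so it is parallel to $d_1$, $d_2$ or $\partial\Sigma$. In every case $f$ fixes the class of $\gamma$, and both curves of $\partial A$ lie in $G$-faces.

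Every $G$-face has a copy of $B_\tau$ on one side. By the two cases, no annulus of $T$ in $B_\tau$ ends on a curve parallel to $d_1$ or $d_2$. So these curves do not occur. Hence every curve in which $T$ meets a face is peripheral in that face, and every annulus $A$ is parallel to an annulus of $\partial Z$. A peripheral curve cuts off a unique collar of its face, so these parallelisms fit together to give a homotopy of $T$ into $\partial Z$. By \cite[Lemma 5.3]{Wa}, $T$ is boundary parallel.
\end{proof}

Write $X_n=\HH/\Gamma_n$ and $\pi=\pi_1(F)$, with base point in $\partial F$. For $i=1,2$, let $\iota_{n,i}:\pi\to\Gamma_n$ be an injection induced by $F_i\subset X_n$.

\begin{lem}\label{maln}
Let $\gamma\in\Gamma_n$. If $\iota_{n,i}(\pi)\cap\gamma\,\iota_{n,i'}(\pi)\,\gamma^{-1}$ is nonabelian, then $i=i'$ and $\gamma\in\iota_{n,i}(\pi)$.
\end{lem}

\begin{proof}
Consider the Bass--Serre tree dual to $F_1\cup F_2$. If the conclusion fails, the intersection fixes two distinct edges, hence two distinct edges with a common vertex. It is then isomorphic to a subgroup of $\pi_1(Y)$ preserving each of two distinct boundary planes of the universal cover of $Y-P$, in the metric of Lemma \ref{hyp}. Two disjoint planes in $\HH$ have either a unique common perpendicular or a unique common ideal point. The subgroup is trivial in the first case and abelian in the second.
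\end{proof}

Finally, write $N=\HH/\Gamma_N$. Let $\rho:\pi\to\Gamma_N$ be the inclusion of the fiber group and $\Delta=\rho(\pi)$, so that $\wN=\HH/\Delta$. Then $\Gamma_N=\Delta\rtimes\langle t\rangle$, where $t\rho(a)t^{-1}=\rho(\phi_*a)$ for $a\in\pi$. The limit set of $\Delta$ is the whole sphere, so $\Delta$ has trivial centralizer in $\Isom$.

\section{Proof of theorem \ref{links}}\label{prooflinks}

\begin{thmlinks}
The links $L_n$ are hyperbolic, and $W-L_n$ Benjamini--Schramm converges to $\wN$.
\end{thmlinks}

Hyperbolicity was shown in Lemma \ref{hyp}. For convergence, we first bound $\vol(X_n)$ from above by about $2n\vol(N)$. We then find about $2n$ disjoint regions in $X_n$, each of volume nearly $\vol(N)$, from which $X_n$ looks like $\wN$. They are indexed by
$$I_n=\{(i,k): i\in\{1,2\},\ k\in\mathbb Z,\ \sqrt n\le k\le n-\sqrt n\}.$$
Note that $|I_n|/2n\to1$. A sequence of triples $(n,i,k)$ is \textit{admissible} if $n\to\infty$ and $(i,k)\in I_n$.

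\begin{step}\label{s1}
\textit{We have $\limsup \vol(X_n)/2n\le\vol(N)$.}
\end{step}

We use real singular chains with the $\ell^1$-norm $|\cdot|$. A finite volume hyperbolic $3$-manifold $X$ satisfies $\vol(X)=v_3\|X,\partial X\|$. Here $v_3$ is the volume of the regular ideal tetrahedron and $\|X,\partial X\|$ is the infimum of the norms of relative fundamental cycles \cite{Th0,Fr}.

Let $z$ be a relative fundamental cycle of $(N,\partial N)$. Lift each of its simplices to $\wN=F\times\mathbb R$, obtaining a chain $\tilde z$ of the same norm. Let $s$ be the generator of the deck group that covers $\phi$ under the projection to $F$. Multiplication by $s-1$ is injective on $C_*(\wN,\partial\wN)$, with cokernel $C_*(N,\partial N)$. Hence $\partial\tilde z=(s-1)\tilde w$ for a relative $2$-cycle $\tilde w$. Its class is the image of the fundamental class under the connecting map of the Wang sequence, which is $\pm[F,\partial F]$. Projecting to $F$ and adjusting the sign, we get $z_1\in C_3(F,\partial F)$ and a relative fundamental cycle $w$ of $F$ with
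$$\partial z_1=\phi_*w-w,\qquad |z_1|\le|z| .$$
The chain $z_n=\sum_{k=0}^{n-1}\phi_*^kz_1$ satisfies $\partial z_n=\phi^n_*w-w$ and $|z_n|\le n|z|$.

Choose $y\in C_3(Y,P)$ that represents the fundamental class of $(Y,\partial Y)$ and whose boundary is the signed sum of the copies of $w$ in the four $F$-faces. Any representative can be corrected to such a $y$ by a chain in $\partial Y$, because its boundary is homologous to this sum in $(\partial Y,P)$. The chain $y$ does not depend on $n$.

In $(X_n,\partial X_n)$, the boundary of $y$ consists of $\pm(\phi^n_*w-w)$ on each of $F_1,F_2$. Adding a copy of $\mp z_n$ on each $F_i$ gives a relative cycle. It has local degree one at interior points of $Y$, so it is a fundamental cycle. Thus $\|X_n,\partial X_n\|\le|y|+2n|z|$. Divide by $2n$, let $n\to\infty$, and take the infimum over $z$.

\begin{step}\label{s2}
\textit{There are $g_{n,i,k}\in\Isom$ such that the representations
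$$\sigma_{n,i,k}(a)=g_{n,i,k}\;\iota_{n,i}(\phi_*^ka)\;g_{n,i,k}^{-1}$$
converge to $\rho$ along every admissible sequence.}
\end{step}

Fix an essential non-peripheral simple closed curve $\alpha\subset F$. The group $\pi_1(Y)$ injects in $\Gamma_n$, and $P$ lies in $\partial X_n$. By Theorem \ref{compact}, the copies of $\alpha$ in the four $F$-faces have translation length at most $C$ in $X_n$, with $C$ independent of $n$. On each $F_i$, the copy coming from $B_h$ is $\alpha$ and the copy coming from $B_\tau$ is $\phi^n(\alpha)$. So $\sigma=\iota_{n,i}\circ\phi_*^k\in AH(F)$ satisfies
$$\ell_\sigma(\phi^{-k}(\alpha))\le C,\qquad \ell_\sigma(\phi^{n-k}(\alpha))\le C .$$

Let $\kappa>1$ be the dilatation of $\phi$. As $m\to\infty$, the weighted curves $\kappa^{-m}\phi^{\pm m}(\alpha)$ converge to nonzero measures $\mu^\pm$ on the two invariant laminations of $\phi$. Along an admissible sequence both $k$ and $n-k$ tend to infinity. So we have weighted curves converging to $\mu^\pm$ whose lengths tend to zero. By Theorem \ref{double}(a) and (b), after conjugation a subsequence converges to a doubly degenerate representation whose ending laminations are the supports of $\mu^\pm$. The representation $\rho$ has the same ending laminations: apply (b) to the constant sequence $\rho$, noting that $\ell_\rho(\phi^m(\alpha))$ does not depend on $m$. By (c), the limit is conjugate to $\rho$ in $\Isom$.

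Fix a metric on $\mathrm{Hom}(\pi,\PSL)$. Let $D(n,i,k)$ be the distance from $\rho$ to the $\Isom$-conjugacy class of $\iota_{n,i}\circ\phi_*^k$. Every admissible sequence has a subsequence along which $D\to0$. Therefore $\max_{I_n}D(n,i,k)\to0$, and it suffices to choose $g_{n,i,k}$ realizing $D(n,i,k)$ to within $1/n$.

\medskip
Put $\Gamma_{n,i,k}=g_{n,i,k}\Gamma_ng_{n,i,k}^{-1}$.

\begin{step}\label{s3}
\textit{Along every admissible sequence, $\Gamma_{n,i,k}$ converges to $\Delta$ in the Chabauty topology. Moreover,}
\begin{equation}\label{ud}
\text{\textit{if $\gamma_n\in\Gamma_{n,i,k}$ and $\gamma_n\to1$, then $\gamma_n=1$ for large $n$.}}
\end{equation}
\end{step}

Abbreviate $\sigma_n=\sigma_{n,i,k}$. Choose noncommuting $a,a'\in\pi$. If $\gamma_n\to1$, then J{\o}rgensen's inequality shows that, for large $n$, the element $\gamma_n$ generates an elementary group with each of $\sigma_n(a),\sigma_n(a')$. Torsion-free discrete elementary groups are abelian, so $\gamma_n$ commutes with both. Hence $\gamma_n=1$. This proves (\ref{ud}). In particular, two sequences of elements of $\Gamma_{n,i,k}$ with the same limit eventually agree.

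Let $\Gamma$ be the Chabauty limit of a subsequence. By (\ref{ud}) it is discrete and torsion-free, and by Step \ref{s2} it contains $\Delta$. Suppose $\Gamma\ne\Delta$. In both cases of Theorem \ref{cover} there is $e\in\Gamma-\Delta$ such that $\Delta\cap e^{-1}\Delta e$ has finite index in $\Delta$. So there are noncommuting $a_1,a_2\in\pi$, and elements $a_1',a_2'\in\pi$, with $e\rho(a_j)e^{-1}=\rho(a_j')$.

Take $\gamma_n\in\Gamma_{n,i,k}$ converging to $e$, and fix a large $n$. By (\ref{ud}),
$$\gamma_n\sigma_n(a_j)\gamma_n^{-1}=\sigma_n(a_j')\qquad(j=1,2).$$
Lemma \ref{maln} gives $\gamma_n=\sigma_n(u)$ for some $u\in\pi$. As $\sigma_n$ is faithful, $ua_ju^{-1}=a_j'$. Then $\rho(u)^{-1}e\in\Gamma$ commutes with $\rho(a_1)$ and $\rho(a_2)$, so it is trivial. This contradicts $e\notin\Delta$. Thus every subsequential limit is $\Delta$, and the claim follows from compactness of the Chabauty space.

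\medskip
Let $p_{n,i,k}:\HH\to X_n$ be the covering map $x\mapsto\Gamma_n\,g_{n,i,k}^{-1}x$. Its deck group is $\Gamma_{n,i,k}$. Let $\Omega$ be a compact subset of the interior of a Dirichlet domain for $\Gamma_N$.

\begin{step}\label{s4}
\textit{For large $n$, the maps $p_{n,i,k}|_\Omega$, for $(i,k)\in I_n$, are injective and have pairwise disjoint images.}
\end{step}

Suppose not. Then for infinitely many $n$ there are distinct triples $(i,k,x)$ and $(i',k',x')$ in $I_n\times\Omega$ with $p_{n,i,k}(x)=p_{n,i',k'}(x')$. Write $g=g_{n,i,k}$ and $g'=g_{n,i',k'}$. There is $\gamma\in\Gamma_n$ such that $e_n=g\gamma g'^{-1}$ sends $x'$ to $x$. All of these depend on $n$. Since $\Omega$ is compact, we may assume that $e_n$ converges to some $e\in\Isom$, and then $e\Omega\cap\Omega\neq\emptyset$.

The isometry $e_n$ conjugates $\Gamma_{n,i',k'}$ to $\Gamma_{n,i,k}$. By Step \ref{s3}, $e$ normalizes $\Delta$. Let $\theta$ be the automorphism of $\pi$ given by $e\rho(a)e^{-1}=\rho(\theta a)$. For each $a\in\pi$, the elements $e_n\sigma_{n,i',k'}(a)e_n^{-1}$ and $\sigma_{n,i,k}(\theta a)$ of $\Gamma_{n,i,k}$ have the same limit. Apply (\ref{ud}) to a finite generating set of $\pi$, and fix a large $n$. We get
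$$\gamma\,\iota_{n,i'}(\phi_*^{k'}a)\,\gamma^{-1}=\iota_{n,i}(\phi_*^k\theta a)\qquad\text{for all }a\in\pi .$$
By Lemma \ref{maln}, $i=i'$ and $\gamma=\iota_{n,i}(\phi_*^ku)$ for some $u\in\pi$. Hence $\theta a=u\,(\phi_*^{k'-k}a)\,u^{-1}$. Since $\Delta$ has trivial centralizer,
$$e=\rho(u)\,t^{k'-k}\in\Gamma_N .$$
But $e\Omega$ meets $\Omega$, so $e=1$. Thus $k=k'$ and $u=1$. It follows that $g=g'$ and $\gamma=1$, and therefore $x=x'$. This is a contradiction.

\begin{step}\label{s5}
\textit{Conclusion.}
\end{step}

Let $U:\mathcal H\to[-1,1]$ be continuous, and let $\eta>0$. Choose $\Omega$ with $\vol(\Omega)\ge(1-\eta)\vol(N)$. For $x\in\HH$ let $\bar x$ be its image in $\wN$.

Chabauty convergence of torsion-free discrete groups gives geometric convergence of their quotients. So Step \ref{s3} shows that
\begin{equation}\label{pointed}
(X_n,p_{n,i,k}(x_n))\longrightarrow(\wN,\bar x)
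\end{equation}
along every admissible sequence, whenever $x_n\to x$ in $\Omega$. By compactness of $\Omega$, the difference $U(X_n,p_{n,i,k}(x))-U(\wN,\bar x)$ tends to zero uniformly over $I_n\times\Omega$.

Let $E_n\subset X_n$ be the union of the sets $p_{n,i,k}(\Omega)$. By Step \ref{s4},
\begin{equation}\label{avg}
\frac{\vol(E_n)}{2n}\to\vol(\Omega),\qquad
\frac1{2n}\int_{E_n}U(X_n,x)\,dx\to\int_\Omega U(\wN,\bar x)\,dx .
\end{equation}
By Step \ref{s1}, $\limsup\vol(X_n-E_n)/2n\le\eta\vol(N)$. Hence
$$\limsup_{n\to\infty}\left|\frac1{2n}\int_{X_n}U(X_n,x)\,dx-\int_NU(\wN,\tilde x)\,dx\right|\le2\eta\vol(N).$$
As $\eta$ is arbitrary, the left side is zero. Taking $U=1$ gives $\vol(X_n)/2n\to\vol(N)$. Dividing the two limits proves the theorem. \qed

\section{Dehn filling on the augmenting circles}\label{filling}

\begin{thmknots}
For large $n$ the fibered knot $K_n$ is hyperbolic. The complements $W-K_n$ Benjamini--Schramm converge to $\wN$, and $\vol(W-K_n)/n\to 2\vol(N)$.
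\end{thmknots}

The exterior $M_n$ is obtained from $X_n$ by filling $2q$ cusps along their meridians. To apply Theorem \ref{fill} we need the following.

\begin{lem}\label{long}
The normalized length in $X_n$ of the meridian of each augmenting circle tends to infinity.
\end{lem}

\begin{proof}
The cusp torus $T$ of the circle contains exactly one boundary curve of $F_1\cup F_2$, say of $F_i$. This curve and the meridian form a basis of $\pi_1(T)$. Let $\delta\in\pi$ represent the curve. Its conjugacy class is fixed by $\phi_*$.

Take $k=\lfloor n/2\rfloor$. By Step \ref{s2}, the parabolics $\sigma_{n,i,k}(\delta)$ converge to the parabolic $\rho(\delta)$. Work in the upper half space model. After conjugating by a convergent sequence of isometries, we may assume that they all equal $\zeta\mapsto\zeta+1$. The stabilizer of $\infty$ in $\Gamma_{n,i,k}$ is then a lattice of translations $\mathbb Z+\mathbb Z\omega_n$, where $\omega_n$ is the meridian.

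By (\ref{ud}), the nonzero vectors of these lattices stay away from $0$. If the areas $|\mathrm{Im}\,\omega_n|$ were bounded along a subsequence, then a further subsequence of the lattices would converge to a lattice of rank two. By Step \ref{s3} the free group $\Delta$ would contain $\mathbb Z^2$, which is absurd. So $|\mathrm{Im}\,\omega_n|\to\infty$. The normalized length of the meridian is $|\omega_n|/|\mathrm{Im}\,\omega_n|^{1/2}\ge|\mathrm{Im}\,\omega_n|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
By Lemma \ref{long} and Theorem \ref{fill}, for large $n$ the manifold $M_n$ is hyperbolic and $\vol(M_n)<\vol(X_n)$. So the bound of Step \ref{s1} holds for $M_n$. Moreover there are $\epsilon_n\to0$ and $(1+\epsilon_n)$-bilipschitz embeddings
$$\Phi_n:\{x\in X_n:\inj_{X_n}(x)\ge\epsilon_n\}\longrightarrow M_n .$$

Fix $\Omega$ as in Step \ref{s5}, and let $R>0$. By (\ref{pointed}), the injectivity radius on the $R$-neighborhood of $E_n$ has a positive lower bound independent of large $n$. So this neighborhood eventually lies in the domain of $\Phi_n$. Composing with $\Phi_n$, we see that (\ref{pointed}) also holds for the pointed manifolds $(M_n,\Phi_np_{n,i,k}(x_n))$.

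The maps $\Phi_n$ are injective and their Jacobians tend uniformly to $1$. Hence (\ref{avg}) holds with $M_n$ and $\Phi_n(E_n)$ in place of $X_n$ and $E_n$. The rest of Step \ref{s5} used only (\ref{avg}) and the volume bound. It therefore gives both $\vol(M_n)/2n\to\vol(N)$ and convergence to $\wN$.
\end{proof}

\begin{example}
Let $J$ be the unknot in $S^3$ and $N$ the figure-eight knot complement, so that $r=q=1$. Then $\Sigma_0$ is the fiber of the connected sum of a trefoil and a Hopf link. Each $K_n$ is a genus two knot whose fiber is a plumbing of four positive Hopf bands. Here $\vol(S^3-K_n)/n\to4v_3$, and the complements Benjamini--Schramm converge to the infinite cyclic cover of the figure-eight knot complement.
\end{example}

\section{Knots converging to hyperbolic space}\label{towers}

\begin{thmspace}
There is a sequence of hyperbolic fibered knots in $S^3$ whose complements Benjamini--Schramm converge to $\HH$. More generally, such a sequence exists in every $W$, with fibers obtained from the fiber of any given fibered link $J\subset W$ by plumbing positive Hopf bands.
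\end{thmspace}

We combine Theorem \ref{knots} with a standard consequence of residual finiteness.

\begin{lem}\label{tower}
For all $R,\eta>0$ there is a cusped bundle $N$ in which the points of injectivity radius less than $R$ have total volume less than $\eta\vol(N)$.
\end{lem}

\begin{proof}
Let $N_0=\HH/\Gamma_0$ be the figure-eight knot complement. Choose a compact set $Q\subset\HH$ whose image in $N_0$ has volume greater than $(1-\eta)\vol(N_0)$. Only finitely many nontrivial elements of $\Gamma_0$ move a point of $Q$ by at most $2R$. By residual finiteness, some normal subgroup of finite index contains none of them. Let $N$ be the corresponding cover, which is again a cusped bundle. Since the subgroup is normal, every point of $N$ lying over the image of $Q$ has injectivity radius at least $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
Fix $m\ge1$, and take $N$ from Lemma \ref{tower} with $R=m+1$ and $\eta=1/m$. The injectivity radius at the base point is a continuous map $\mathcal H\to(0,\infty]$. So there is a continuous $U:\mathcal H\to[0,1]$ that equals $1$ where this radius is at most $m$, and $0$ where it is at least $m+1$.

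Injectivity radius does not decrease in covers. Hence the average of $U(\wN,\tilde x)$ over $N$ is less than $1/m$. By Theorem \ref{knots}, one of the knots $K_n$ built from $N$ and $J$ is hyperbolic and has average of $U$ less than $1/m$ over its complement. Call it $K^{(m)}$. Then
$$\frac{\vol\{x\in W-K^{(m)}:\inj(x)\le m\}}{\vol(W-K^{(m)})}<\frac1m .$$
Thus the complements of the knots $K^{(m)}$ satisfy (\ref{BS}). For the first assertion, take $J$ to be the unknot in $S^3$.
\end{proof}

\begin{remark}
By Giroux \cite{Gx}, every positive cooriented contact structure on $W$ is supported by an open book, and plumbing positive Hopf bands does not change the supported structure. So every such structure is supported by open books with connected hyperbolic bindings whose complements Benjamini--Schramm converge to $\HH$.
\end{remark}

\end{document}
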